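\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ques}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\bH}{\mathbf H}
\newcommand{\bI}{\mathbf I}
\newcommand{\bb}{\mathbf b}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
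\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\err}{err}

\title[Stationary measures in Teichm\"uller dynamics]{Stationary measures in Teichm\"uller dynamics are affine unless the traces are integral}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Eskin and Mirzakhani classified the stationary measures on $\cH_g$ for absolutely continuous random walks on $\SL_2(\RR)$. We treat finitely supported walks that generate a Zariski dense subgroup $\Gamma$, of any critical exponent. Suppose that some trace of $\Gamma$ is not an algebraic integer, or that its invariant trace field has degree greater than $g$. Then every ergodic stationary measure is affine, and every $\Gamma$-orbit has the same closure as the $\SL_2(\RR)$-orbit containing it. Veech groups show that an arithmetic hypothesis is necessary.
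\end{abstract}
\maketitle

\section{Introduction}
Let $\cH_g$ be the moduli space of translation surfaces of genus $g\ge2$ and area one, regarded as the disjoint union of its strata. The group $G=\SL_2(\RR)$ acts on it. This action renormalizes interval exchanges and billiards in rational polygons.

The action of the whole group is rigid. Following McMullen's work in genus two \cite{Mc2}, Eskin and Mirzakhani \cite{EM} proved that an ergodic invariant probability measure of the upper triangular group is \emph{affine}: it is the Lebesgue measure $\lambda_\cM$ of an affine manifold $\cM$. They deduced the same for ergodic $\mu$-stationary measures, when $\mu$ is a compactly supported absolutely continuous probability measure on $G$. Here a probability measure $\nu$ is \emph{$\mu$-stationary} if $\mu*\nu=\nu$. Eskin, Mirzakhani and Mohammadi \cite{EMM} then proved that the closure of each $G$-orbit is an affine manifold.

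In homogeneous dynamics the acting group can be much smaller.

\begin{theorem}[Benoist and Quint \cite{BQ}]\label{thm:BQ}
Let $\mu$ be a finitely supported probability measure on $G$ whose support generates a Zariski dense subgroup $\Gamma$. On the quotient of $G$ by a lattice, every ergodic $\mu$-stationary measure is finitely supported or is the Haar measure, and every $\Gamma$-orbit is finite or dense.
\end{theorem}

To our knowledge the corresponding problem on $\cH_g$ has remained open, and orbit closures have not been classified for any Zariski dense discrete subgroup of infinite covolume. There are general rigidity theorems for random diffeomorphisms, by Brown and Rodriguez Hertz \cite{BRH} on surfaces, and by Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFR} and B\'enard and Zhang \cite{BZ} in higher dimension. They rest on hypotheses about the derivative cocycle. On $\cH_g$ such information usually comes from Hodge theory, by averaging over all directions, whereas $\Gamma$ may see only a Cantor set of directions.

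There is also a real obstruction. The stabilizer of a surface, its Veech group, can be Zariski dense and even infinitely generated \cite{Mc1}. Solan \cite{So} proved that a Veech group which is not a lattice has critical exponent at most $1-\varepsilon_g$, but no classification of these groups is known. They do share an arithmetic property.

\begin{definition}
A Zariski dense subgroup $\Gamma<G$ is \emph{$g$-integral} if all its traces are algebraic integers and its invariant trace field $\QQ(\tr(\gamma)^2:\gamma\in\Gamma)$ has degree at most $g$.
\end{definition}

We show that every other Zariski dense subgroup behaves like $G$.

\begin{theorem}\label{thm:main}
Let $\mu$ be a finitely supported probability measure on $G$. Suppose that the group generated by its support is Zariski dense and is not $g$-integral. Then:
\begin{enumerate}
\item Every ergodic $\mu$-stationary measure on $\cH_g$ is affine.
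\item Let $x\in\cH_g$ and $\cM=\overline{Gx}$. If $b_1,b_2,\dots$ are independent with law $\mu$, then almost surely
\[\frac1N\sum_{n=1}^N\delta_{b_n\cdots b_1x}\longrightarrow\lambda_\cM.\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:orbits}
If $\Gamma<G$ is Zariski dense and not $g$-integral, then $\overline{\Gamma x}=\overline{Gx}$ for every $x\in\cH_g$.
\end{corollary}

Among finitely generated Zariski dense subgroups, this excludes only countably many conjugacy classes. For example, it applies in every genus to the free discrete group generated by $\left(\begin{smallmatrix}1&5/2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\5/2&1\end{smallmatrix}\right)$.

Chaika and Eskin \cite{CE} proved that on every surface, Lebesgue almost every direction is Birkhoff generic. We obtain this for measures of arbitrarily small dimension. Put $a_t=\operatorname{diag}(e^t,e^{-t})$.

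\begin{corollary}\label{cor:directions}
Let $\mu$, $x$ and $\cM$ be as in Theorem \ref{thm:main}. For almost every direction with respect to the $\mu$-stationary measure on $\PP^1(\RR)$, if $k$ is a rotation that makes this direction vertical, then $\frac1T\int_0^T\delta_{a_tkx}\,dt\to\lambda_\cM$.
\end{corollary}

We do not classify the stationary measures of $g$-integral groups such as $\SL_2(\ZZ)$. Besides finite orbits, they include the area measure on a family of covers of the square torus with a moving branch point.

\begin{ques}
For a $g$-integral group, is every ergodic stationary measure either affine or carried by finitely many leaves of the absolute period foliation?
\end{ques}

\subsection{On the proof}
Our plan comes from Solan \cite{So,So0}. There, subgroups of critical exponent close to $1$ give measures on thin sets of geodesics. These measures are not horocycle invariant, but an entropy count, made digit by digit, shows that their limits are. Hence \cite{EM} applies to the limits. Additive Margulis functions keep the limits away from smaller manifolds, and an equivariant section of a Grassmannian bundle gives a contradiction. Solan calls this the impossible section method, and traces it to \cite{EFW,BFMS}.

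Our group may have small critical exponent, so the entropy has to be found elsewhere. We find it in the direction of the geodesic flow. The recent past and near future of a trajectory locate the geodesic that it follows, but not its position on that geodesic. The \emph{scale dimension} $\vartheta(\nu)\in[0,1]$ of Definition \ref{def:scale} measures the remaining uncertainty.

\begin{proposition}\label{prop:method}
Let $\mu$ be finitely supported, with support generating a Zariski dense group $\Gamma$, and let $\nu$ be an ergodic $\mu$-stationary measure.
\begin{enumerate}
\item[(a)] If $\vartheta(\nu)>0$, then $\nu$ is affine.
\item[(b)] If $\vartheta(\nu)=0$, then $\nu$ has a thin section (Definition \ref{def:thin}).
\item[(c)] If $\nu$ has a thin section, then $\Gamma$ is $g$-integral.
\end{enumerate}
\end{proposition}

For Part (a), we find a block of digits of the position that is random, yet almost independent of the future. Comparing two futures shows that certain conditional measures are almost invariant under a very small unipotent element. Their expanded limits are exactly invariant. The use of two futures is the basis of the drift arguments in \cite{BQ,EM}. Independence yields invariance as in the high entropy method of Einsiedler and Katok \cite{EK}. The independence itself is related to Ledrappier's invariance principle \cite{Le} and to the product structure of Barreira, Pesin and Schmeling \cite{BPS}.

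A thin section is an equivariant family of subspaces whose law has dimension zero. In Part (c), many words must then send one subspace to almost the same place. This makes their quotients almost intertwine with integer matrices, and Liouville's inequality turns ``almost'' into an equality. A similar passage appears in Hochman's work on exact overlaps \cite{Ho}.

\subsection{Structure of the paper}
Section \ref{sec:notation} fixes notation and states the results we quote. Section \ref{sec:limits} deduces equidistribution from the classification of stationary measures. Section \ref{sec:invariance} proves Part (a). Section \ref{sec:completion} proves Parts (b) and (c) and the results stated above. Appendix \ref{app} contains a large deviation estimate.

\section{Notation and preliminaries}\label{sec:notation}

\begin{definition}[Teichm\"uller dynamics]
Fix a stratum of $\cH_g$. Let $\cH$ be the finite cover obtained by labelling the zeros and fixing a level $3$ structure. It is a manifold, and its points have no automorphisms. Stationary measures lift to $\cH$ and affine measures project to affine measures, so it is enough to work in $\cH$.

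For $z\in\cH$ with underlying surface $S$ and set of zeros $\Sigma$, put $H_z=H^1(S,\Sigma;\RR)$ and $d=\dim H_z$. This space carries a lattice and the intersection form $\langle\cdot,\cdot\rangle$, whose kernel consists of the purely relative classes. Each $b\in G$ identifies $H_z$ with $H_{bz}$; this is the Kontsevich--Zorich cocycle. We write the period coordinates as a linear map $\omega_z:\RR^2\to H_z$, given by $\omega_z(v_1,v_2)=[v_1\,dy-v_2\,dx]$. Its image is the tautological plane $T_z$, and
\begin{equation}\label{eq:periods}
\omega_{bz}\,b=\omega_z,\qquad\langle\omega_zv,\omega_zv'\rangle=\det(v,v').
\end{equation}

We use the norm of Avila, Gou\"ezel and Yoccoz \cite{AGY} on $H_z$ and on $H_z\otimes\RR^2$. It is $\|v\|_z=\sup_e|v(e)|/|e|$, where $e$ ranges over saddle connections and $|e|$ is the length. It is continuous in $z$, and $\|v\|_{bz}\le\|b\|\|v\|_z$ for $v\in H_z$. The associated distance is locally bi-Lipschitz to the distance in period coordinates, and
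\begin{equation}\label{eq:lip}
\dist(bz,bz')\le\|b\|^2\dist(z,z').
\end{equation}
\end{definition}

Let $U<G$ be the upper triangular unipotent group and $P=\{a_t\}U$.

\begin{theorem}[\cite{EM,EMM}]\label{thm:EM}
There are countably many affine manifolds in $\cH$, and the closure of every $G$-orbit is one of them. Every $P$-invariant probability measure on $\cH$ is a convex combination of affine measures.
\end{theorem}

An affine manifold is embedded outside a closed invariant null set. By Moore's theorem its measure is ergodic under every unbounded subgroup of $G$.

\begin{definition}[Random walk notation]
From now on $\mu$ is finitely supported and its support generates a Zariski dense group $\Gamma$. Choose $R$ with $\|b\|\le e^R$ on the support. Let $\bb=(b_n)_{n\in\ZZ}$ be independent with law $\mu$, let $\sigma$ be the shift, and put $b_{m,n}=b_n\cdots b_{m+1}$ and $\bb^+=(b_n)_{n>0}$. We use the following results of Furstenberg; see \cite{BQbook}.

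The Lyapunov exponent $\chi=\lim\frac1n\EE\log\|b_{0,n}\|$ is positive, and
\begin{equation}\label{eq:furst}
\tfrac1n\EE\log|b_{0,n}v|\longrightarrow\chi\quad\text{uniformly over unit vectors }v\in\RR^2.
\end{equation}
The unstable and stable lines at time $n$ are spanned by unit vectors $u_n$ and $s_n$. They are functions of $(b_i)_{i\le n}$ and $(b_i)_{i>n}$ respectively, and their laws have no atoms. Almost surely $\|b_{-l,0}\|\to\infty$, and every limit point of $b_{-l,0}/\|b_{-l,0}\|$ has image $\RR u_0$. If $\nu$ is stationary, then $b_{-l,0}\nu$ converges almost surely to a probability measure $\nu_\bb$, with $\nu_{\sigma\bb}=b_1\nu_\bb$ and $\EE\nu_\bb=\nu$.

Put $\bar s_n=s_n/\det(u_n,s_n)$, and let $F_n\in G$ have columns $u_n,\bar s_n$. Then
\begin{equation}\label{eq:diag}
F_n^{-1}b_nF_{n-1}=\pm a_{t_n},\qquad t_n=\log|b_nu_{n-1}|,\qquad |t_n|\le R,\qquad\EE t_n=\chi.
\end{equation}
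\end{definition}

An ergodic stationary measure $\nu$ defines an ergodic stationary process $(b_n,z_n)_{n\in\ZZ}$ in which $z_n=b_nz_{n-1}$ has law $\nu$. The \emph{past} $(b_n,z_n)_{n\le0}$ is independent of $\bb^+$.

\begin{lemma}\label{lem:gap}
For this process, the Lyapunov exponents on $H_z/T_z$ lie strictly between $-\chi$ and $\chi$.
\end{lemma}
\begin{proof}
The cocycle is trivial on purely relative classes. It remains to consider the symplectic complement of $T_z$ in absolute cohomology. By Forni \cite[\S2]{Fo}, the logarithm of the Hodge norm of a vector in this space has derivative at most $1$ in absolute value along $a_t$. On each compact set the bound improves to a constant less than $1$.

The points $y_n=F_n^{-1}z_n$ form a stationary sequence, and by \eqref{eq:diag} they lie, up to sign, on one geodesic. Choose a compact set that misses $y_0$ with probability less than $\chi/2R$. By the ergodic theorem, the geodesic spends at least half of its time within flow time $R$ of this set or its negative. This gives the gap. The matrices $F_n$ and the comparison between norms contribute stationary factors, which do not change exponents.
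\end{proof}

\begin{lemma}\label{lem:LD}
Let $\mathbb K$ be a local field of characteristic zero. Let $w$ be a product of $n$ independent matrices with a fixed finitely supported law, whose support generates an unbounded Zariski dense subgroup of $\SL_2(\mathbb K)$. There is $c>0$ such that for all large $n$ and every linear functional $\phi$ of norm at least $1$ on $2\times2$ matrices,
\[\PP(|\phi(w)|\le1)\le e^{-cn}.\]
\end{lemma}
This follows from standard estimates; see Appendix \ref{app}.

\begin{definition}[Entropy notation]
We write $\bH$ for Shannon entropy and $\bI$ for mutual information, both in bits. If $X$ takes values in a compact manifold, $[X]_L$ is the dyadic cube of side $2^{-L}$ containing it, in a fixed Euclidean embedding. For this purpose we regard $\RR^d$ as a subset of the sphere. For a real number $\beta$, we let $[\beta]_L$ be the first $L$ binary digits of its \emph{fractional part}. We use Fano's inequality in the form
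\begin{equation}\label{eq:fano}
\bH([X]_L\mid Z)\le C+CL\cdot\PP\big(|X-f(Z)|>2^{-L}\big),
\end{equation}
where $f$ is any function and $C$ depends only on the manifold.

Given sequences of random variables indexed by $L$, we say that $Z$ \emph{determines $X$ to level $L$} if $2^L|X-f_L(Z)|\to0$ in probability for some functions $f_L$. Then $\bH([X]_L\mid Z)=o(L)$. If the law of $X$ is fixed, $Z$ also determines every locally Lipschitz function of $X$ to level $L$.

The \emph{truncation} of a countably valued variable keeps its first $L$ values and merges the others. It has entropy $o(L)$ and agrees with the variable with probability tending to one.
\end{definition}

\section{Non-degenerate limits of trajectories}\label{sec:limits}
This section plays the role of \cite[\S3]{So}. Fix $x\in\cH$, and put $x_i=b_{0,i}x$ and $\cM=\overline{Gx}$.

\begin{theorem}\label{thm:limits}
If every ergodic $\mu$-stationary measure on $\cH$ is affine, then almost surely $\frac1N\sum_{i<N}\delta_{x_i}\to\lambda_\cM$.
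\end{theorem}

\subsection{Preliminary results}
Two saddle connections \emph{cross} if they are distinct and their interiors meet. A family without crossings has at most $m_0$ members, where $m_0$ is the number of edges of a triangulation.

\begin{lemma}[{\cite{KMS}; see \cite[\S6]{MW}}]\label{lem:KMS}
There is $C_0\ge1$, depending on the stratum, with the following property. Let $E$ be a nonempty family of saddle connections of length at most $\ell$, without crossings, which is not a triangulation. Then $E$ has a member $e$ such that, if a saddle connection of length $\ell'$ crosses $e$, then $E$ can be enlarged without crossings by a saddle connection of length at most $C_0(\ell+\ell')$.
\end{lemma}
One takes for $e$ a side of a complementary region that is not a triangle.

As with the additive Margulis functions of \cite{So0}, we use functions with bounded increments and require them to decrease only on part of the space. Put $\Delta_nf(z)=\int f(bz)\,d\mu^{*n}(b)-f(z)$.

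\begin{lemma}\label{lem:drift}
Let $f:Gx\to[0,\infty)$, and suppose that $f(bz)-f(z)$ is bounded for $b$ in the support of $\mu$. Then for every $n$, almost surely $\liminf_N\frac1N\sum_{i<N}\Delta_nf(x_i)\ge0$.
\end{lemma}
\begin{proof}
Along each residue class of $i$ modulo $n$, the variables $f(x_{i+n})-f(x_i)-\Delta_nf(x_i)$ are bounded martingale differences. Their averages therefore tend to zero. The sum $\sum_{i<N}(f(x_{i+n})-f(x_i))$ telescopes and is bounded below.
\end{proof}

\subsection{Proof of Theorem \ref{thm:limits}}
\begin{claim}\label{claim:tight}
Almost surely the empirical measures are tight.
\end{claim}
\begin{proof}
Let $0<\varepsilon<\chi/2$. By \eqref{eq:furst}, choose $n$ so that for every unit vector $v$,
\[\EE\log\frac{\|b_{0,n}\|}{|b_{0,n}v|}\le\varepsilon n,\qquad\EE\log|b_{0,n}v|\ge\frac{\chi n}2.\]
For a saddle connection $e$, let $\ell(e)$ be the least length of a saddle connection crossing it. Given $\theta>0$, put
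\[\phi(e)=\log\frac{\min(\ell(e),\theta)}{|e|},\qquad f(z)=\sum_e\max(\phi(e)-2Rn,0).\]
Two saddle connections with $\phi>0$ cannot cross, since each would be shorter than the other. So there are at most $m_0$ of them. One step of the walk changes $\phi$ by at most $2R$. Hence $f$ has bounded increments, and only saddle connections with $\phi>0$ on $z$ contribute to $\Delta_nf(z)$. Each contributes at most $\varepsilon n$, because
\[\phi(be)-\phi(e)\le\log\big(\|b\||e|/|be|\big).\]

Let $Z_\theta$ be the set of surfaces having some $e$ with $\ell(e)\ge\theta$ and $|e|\le\theta e^{-4Rn}$. For this $e$ we have $\phi\ge2Rn$ during $n$ steps, and $\phi(be)-\phi(e)\le-\log(|be|/|e|)$. Thus
\[\Delta_nf\le m_0\varepsilon n-\tfrac12\chi n\,1_{Z_\theta}.\]
By Lemma \ref{lem:drift}, the upper frequency of visits to $Z_\theta$ is at most $2m_0\varepsilon/\chi$.

Choose $\theta_0$ so that no surface of area one has a triangulation with all edges of length at most $\theta_0$. Put $\theta_{i+1}=\theta_ie^{-4Rn}/2C_0$. Suppose that $z$ has a saddle connection of length at most $\theta_{m_0}$. Let $k_i$ be the largest size of a family without crossings whose lengths are at most $\theta_i$. Then $m_0>k_0\ge\dots\ge k_{m_0}\ge1$, so $k_i=k_{i+1}$ for some $i<m_0$. Lemma \ref{lem:KMS}, applied to a family realizing $k_{i+1}$, shows that $z\in Z_{\theta_i/2C_0}$. Hence the upper frequency of visits to the complement of a compact set is at most $2m_0^2\varepsilon/\chi$.
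\end{proof}

By Claim \ref{claim:tight} and Breiman's law of large numbers \cite{BQbook}, almost surely every limit $\nu_\infty$ of the empirical measures is a stationary probability measure. It is therefore a convex combination of affine measures supported in $\cM$. Suppose that $\nu_\infty\ne\lambda_\cM$, and let $\cN\subsetneq\cM$ have the least dimension among the manifolds that occur. Then $\nu_\infty|_\cN=q\lambda_\cN$ with $q>0$, and $Gx$ misses $\cN$. Put
\[f_\delta(z)=\max\big(\log(\delta/\dist(z,\cN)),0\big).\]
Its increments are at most $2R$ by \eqref{eq:lip}. By countability, we may assume that Lemma \ref{lem:drift} holds for all $\cN$, all $n$ and all rational $\delta>0$.

At an embedded point of $\cN$, the normal space is $V_z\otimes\RR^2$, where $V_z$ is a quotient of $H_z/T_z$. An element $b$ acts by $A(b,z)\otimes b$, where $A$ is the quotient cocycle. Up to a bounded factor,
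\[\|(A\otimes b)v\|\ge\|A^{-1}\|^{-1}\|(\Id\otimes b)v\|.\]
Apply \eqref{eq:furst}, Lemma \ref{lem:gap} for $\lambda_\cN$, and Egorov's theorem. We obtain $c>0$ with the following property. For each $\varepsilon>0$ there are $n$ and a compact set $K'$ of embedded points, with $\lambda_\cN(K')>1-\varepsilon$, such that
\[\int\log\|(A(b,z)\otimes b)v\|\,d\mu^{*n}(b)\ge2cn\]
for all $z\in K'$ and all unit normal vectors $v$.

By linearization, $\Delta_nf_\delta\le-cn$ on $O\setminus\cN$ for some open neighbourhood $O$ of $K'$. Also $\Delta_nf_\delta\le2Rn$ everywhere, and it vanishes outside the closed set $O_\delta=\{\dist(\cdot,\cN)\le\delta e^{2Rn}\}$. Lemma \ref{lem:drift} gives
\[0\le2R\,\nu_\infty(O_\delta)-(2R+c)(1-\varepsilon)q.\]
As $\delta\to0$ we have $\nu_\infty(O_\delta)\to q$. For small $\varepsilon$ this is a contradiction. \qed

\section{Invariance from entropy}\label{sec:invariance}
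Fix an ergodic stationary measure $\nu$ and its process $(b_n,z_n)$.

\subsection{The scale dimension}
A \emph{marking} of $z$ is an isomorphism $H_z\to\RR^d$ induced by a homeomorphism to a fixed surface that respects orientation and labels. Choose a compact set $K$ with $\nu(K)>0$ inside one period chart, and a locally constant marking on that chart. We mark $z_n$ by transporting the marking from the last point $z_i\in K$ with $i\le n$.

In these markings, the period map is $\omega_n:\RR^2\to\RR^d$, the cocycle is given by matrices $M_n\in\GL_d(\ZZ)$, and
\begin{equation}\label{eq:cocycle}
\omega_nb_n=M_n\omega_{n-1}.
\end{equation}
Each $M_n$ preserves the intersection form and is the identity on its kernel. We have $M_n=\Id$ unless $z_n\in K$. In that case $\log\|M_n^{\pm1}\|$ is at most a constant times the time since the previous visit. By Kac's lemma $\log\|M_n^{\pm1}\|$ is integrable, so the symbol $J_n=(b_n,M_n)$ has finite entropy. Write
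\[J_{m,n}=(J_{m+1},\dots,J_n),\qquad M_{m,n}=M_n\cdots M_{m+1},\]
\[\eta_n=\omega_nu_n,\qquad\xi_n=\omega_ns_n,\qquad\beta_n=\log|\eta_n|,\qquad\alpha_n=\log|\xi_n|.\]
A hat denotes normalization to Euclidean length one.

\begin{lemma}\label{lem:shift}
Let $A$ be a large integer, $n=AL$ and $L\to\infty$. Then $J_{-n,0}$ determines the lines $\RR u_0,\RR\eta_0$ to level $2L$, and $J_{0,n}$ determines the lines $\RR s_0,\RR\xi_0$ to level $2L$. Moreover, the three quantities
\[\bH([\beta_0]_L\mid J_{-n,n}),\qquad\bH([\beta_0]_L\mid J_{-2n,0}),\qquad\bH([\alpha_0]_L\mid J_{0,2n})\]
agree up to $o(L)$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:gap} and \eqref{eq:cocycle}, the extreme exponents of $M$ are $\pm\chi$. They are simple, with Oseledets vectors $\eta_n$ and $\xi_n$. So there is $c>0$ such that, with probability tending to one, $\RR\eta_0$ is within $e^{-cn}$ of the longest axis of the image of the unit ball under $M_{-n,0}$. The same argument for $M_{0,n}^{-1}$, $b_{-n,0}$ and $b_{0,n}^{-1}$ completes the first assertion.

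By \eqref{eq:periods} and \eqref{eq:cocycle},
\begin{align}
\alpha_0+\beta_0&=\log|\det(u_0,s_0)|-\log|\langle\hat\eta_0,\hat\xi_0\rangle|,\notag\\
\beta_n-\beta_0&=\log|M_{0,n}\hat\eta_0|-\log|b_{0,n}u_0|,\label{eq:beta}\\
\alpha_{-n}-\alpha_0&=\log|M_{-n,0}^{-1}\hat\xi_0|-\log|b_{-n,0}^{-1}s_0|.\notag
\end{align}
In the last two lines, each matrix stretches the given vector by its operator norm up to a factor $e^{o(n)}$. Hence $J_{-n,n}$ determines all three expressions to level $L$. Given $J_{-n,n}$, the variables $[\beta_0]_L$, $[\beta_n]_L$ and $[\alpha_{-n}]_L$ therefore have the same entropy up to $o(L)$. Stationarity finishes the proof.
\end{proof}

\begin{definition}[Scale dimension]\label{def:scale}
Put
\[\vartheta(\nu)=\lim_{A\to\infty}\limsup_{L\to\infty}\frac1L\bH([\beta_0]_L\mid J_{-AL,0}).\]
The outer limit exists by monotonicity. The set $K$ stays fixed throughout.
\end{definition}

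\subsection{Proof of Proposition \ref{prop:method}(a)}
Assume that $\vartheta=\vartheta(\nu)>0$. We drop the index $0$ from $u,s,\bar s,\eta,\xi,\beta,\omega$. For each large $A$, choose a large $L$ at which the limit superior for $2A$ is nearly attained, and put $n=AL$. By Lemma \ref{lem:shift}, this gives a sequence along which
\begin{equation}\label{eq:indep}
\bH([\beta]_L\mid J_{-n,0})=\vartheta L+o(L),\qquad\bI([\beta]_L;J_{0,n}\mid J_{-n,0})=o(L).
\end{equation}
Until the end of Claim \ref{claim:part}, limits are taken along this sequence.

Partition the manifold of marked surfaces into countably many relatively compact pieces, each with closure inside a period chart. Consider the variable that records the piece containing the marked surface $z_0$, the integer $\lfloor\beta\rfloor$, and small cubes of a fixed size containing $u$ and $\hat\eta$. Let $\cC$ consist of its truncation together with $J_{-n,0}$. Then \eqref{eq:indep} remains true with $\cC$ in place of $J_{-n,0}$. Also $\cC$ determines the vectors $u$ and $\hat\eta$ to level $2L$; denote the approximating unit vectors by $\tilde u$ and $\tilde\eta$.

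\begin{claim}\label{claim:window}
Fix an integer $p\ge12/\vartheta$. There are $j,m\to\infty$ with $j+m\le L$ such that
\[\bH([\beta]_{j+p}\mid\cC,[\beta]_j)\ge\vartheta p/2,\qquad\bI([\beta]_{j+m};J_{0,n}\mid\cC,[\beta]_j)\to0.\]
\end{claim}
\begin{proof}
Use the chain rule and \eqref{eq:indep}. The first quantity is at most $p$, and its sum over $j\le L-p$ is $\vartheta pL+o(L)$. So the first inequality holds for at least $\vartheta L/3$ values of $j$. The sum of the second quantity over $j\le L-m$ is at most $m\,\bI([\beta]_L;J_{0,n}\mid\cC)$. This is $o(L)$ if $m$ grows slowly enough.
\end{proof}

Run the walk from the same past with a second, independent future $\bb'^+$, and denote the resulting objects by primes. Then $\bar s'=\bar s+ru$, where $r\ne0$ almost surely. Define
\[X=e^\beta\omega\bar s=\frac{\xi}{\langle\hat\eta,\xi\rangle},\qquad X'=e^\beta\omega\bar s'=\frac{\xi'}{\langle\hat\eta,\xi'\rangle}.\]
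The vector $X$ depends only on $\hat\eta$ and the line $\RR\xi$, and likewise for $X'$. Nevertheless their difference depends on $\beta$:
\begin{equation}\label{eq:shear}
X'=X+re^{2\beta}\hat\eta.
\end{equation}

Put $\cE=(\cC,[\beta]_j,\bb^+,\bb'^+)$, and let $\pi,\pi'$ be the conditional laws of $X,X'$ given $\cE$. For two probability measures on $\RR^d$, let $D_j$ be the infimum of $\EE\min(1,2^j|Y-Y'|)$ over their couplings $(Y,Y')$. This is a translation invariant metric, bounded by the total variation distance. We write $\pi+v$ for the translate of $\pi$ by $v$.

\begin{claim}\label{claim:almost}
There are $\cE$-measurable events $E$ with $\PP(E)\ge\vartheta/5$, and integers $i\to\infty$ with $j-i\to\infty$, such that for every fixed $Q$,
\[\sup_{|t|\le Q2^{-i}}D_i(\pi,\pi+t\tilde\eta)\longrightarrow0\quad\text{uniformly on }E.\]
\end{claim}
\begin{proof}
Let $y=2^{-j-m}\lfloor2^{j+m}\beta\rfloor$. Outside an $\cE$-measurable event of probability $o(1)$, knowing $y$ is equivalent, given $\cE$, to knowing $[\beta]_{j+m}$. Let $\pi_y,\pi'_y$ be the laws of $X,X'$ given $\cE$ and $y$.

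The two futures are independent of the past, and the steps after time $n$ are independent of the past and $J_{0,n}$. So Claim \ref{claim:window} gives $\bI([\beta]_{j+m};J_{0,n}\mid\cE)\to0$. The pair $(\cC,J_{0,n})$ determines $X$ to level $L$. Pinsker's inequality therefore gives $D_j(\pi_y,\pi)\to0$ in probability. By symmetry $D_j(\pi'_y,\pi')\to0$.

The variable $\cE$ determines $r$ to level $L$; let $\tilde r$ be the approximation. Since $m\to\infty$, equation \eqref{eq:shear} gives $D_j(\pi'_y,\pi_y+\tilde re^{2y}\tilde\eta)\to0$. Altogether
\[D_j(\pi',\pi+\tilde re^{2y}\tilde\eta)\longrightarrow0\quad\text{in probability}.\]
Let $y_1,y_2$ be conditionally independent copies of $y$ given $\cE$, and put $t_*=\tilde r(e^{2y_1}-e^{2y_2})$. The triangle inequality gives $D_j(\pi,\pi+t_*\tilde\eta)\to0$ in probability.

We have $|y_1-y_2|\le2^{-j}$ with probability tending to one. Let $\theta$ be the probability that $|y_1-y_2|\ge2^{-j-p}$. In the opposite case, the dyadic intervals of level $j+p$ containing $y_1,y_2$ are equal or adjacent. By Claim \ref{claim:window},
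\[\vartheta p/2\le\bH([y_1]_{j+p}\mid\cE,[y_2]_{j+p})\le1+\log_23+\theta p,\]
so $\theta\ge\vartheta/4$. The variables $r\neq0$ and $\beta$ have fixed laws. Hence there are a constant $B$, numbers $\varepsilon\to0$, and $\cE$-measurable events $E$ of probability at least $\vartheta/5$, on which some $t_*$ satisfies
\[B^{-1}\le2^j|t_*|\le B,\qquad D_j(\pi,\pi+t_*\tilde\eta)\le\varepsilon.\]

Put $i=j-q$, where $0\le q\le j$. Any $t$ with $|t|\le Q2^{-i}$ is within $B2^{-j}$ of a multiple $lt_*$ with $|l|\le QB2^q$. Thus on $E$,
\[D_i(\pi,\pi+t\tilde\eta)\le QB2^q\varepsilon+B2^{-q}.\]
Let $q\to\infty$ slowly.
\end{proof}

For $v\in\RR^2$ define $N_v(t)\in G$ by $N_v(t)v'=v'+t\det(v,v')v$. For $h\in G$ we have $hN_v(t)h^{-1}=N_{hv}(t)$.

\begin{claim}\label{claim:part}
For almost every sequence $\bb^*$, with unstable vector $u^*=u_0(\bb^*)$, the measure $\nu_{\bb^*}$ dominates an $N_{u^*}$-invariant measure of mass at least $\vartheta/5$.
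\end{claim}
\begin{proof}
Fix a typical $\bb^*$. Choose $l\to\infty$ so that the deterministic matrices $h=b^*_{-l,0}$ satisfy $2^i\le\|h\|^2\le e^{2R}2^i$. The law of $u$ has no atoms, so the variables $\|h\|/|hu|$ are tight and $hu/|hu|\to\pm u^*$ in probability.

Fix $t\in\RR$, and put $\tau=t/|h\tilde u|^2$. The variables $2^i\tau$ are tight. Let $\tilde\beta$ be the approximation of $\beta$ within $2^{-j}$ supplied by $\cE$. Claim \ref{claim:almost} lets us couple two copies of the past, conditionally on $\cE$, so that on $E$,
\[X^{(2)}=X^{(1)}-\tau e^{2\tilde\beta}\tilde\eta+o(2^{-i}).\]
Here and below the estimates hold in probability. The values of $u,\bar s,\hat\eta,\beta$ in the two copies agree up to $o(2^{-i})$. Since $\omega u=e^\beta\hat\eta$ and $\omega\bar s=e^{-\beta}X$, it follows that
\[\omega^{(2)}=\omega^{(1)}N_{\tilde u}(-\tau)+o(2^{-i}).\]
Both marked surfaces lie in the same piece of our partition. By \eqref{eq:periods},
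\[\dist\big(z_0^{(2)},N_{\tilde u}(\tau)z_0^{(1)}\big)=o(2^{-i}).\]

Apply $h$ and use \eqref{eq:lip}. On $E$, the distance between $hz_0^{(2)}$ and $N_{h\tilde u}(\tau)hz_0^{(1)}$ tends to zero, while $N_{h\tilde u}(\tau)\to N_{u^*}(t)$. Consider the measures $\PP(E\cap\{hz_0\in\cdot\})$, which do not depend on $t$. They are dominated by $h\nu$, which tends to $\nu_{\bb^*}$, so they are tight. Any limit of them has the required properties.
\end{proof}

Let $\nu'_\bb$ be the infimum of the measures $N_{u_0}(t)\nu_\bb$ over $t\in\QQ$. It is the largest $N_{u_0}$-invariant measure below $\nu_\bb$, and it is nonzero by Claim \ref{claim:part}. It depends only on $(b_n)_{n\le0}$ and satisfies $\nu'_{\sigma\bb}=b_1\nu'_\bb$. Hence $\nu'=\EE\nu'_\bb$ is stationary and $\nu'\le\nu$. By ergodicity $\nu'$ is a multiple of $\nu$. The martingale convergence theorem gives $\nu'_\bb=\lim b_{-l,0}\nu'$, so $\nu'_\bb$ is the same multiple of $\nu_\bb$. Thus $\nu_\bb$ is $N_{u_0}$-invariant.

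Let $k_\bb$ be the rotation taking $(1,0)$ to $u_0$, and put
\[\rho_\bb=\tfrac12\big(k_\bb^{-1}\nu_\bb+(-k_\bb)^{-1}\nu_\bb\big).\]
This measure is $U$-invariant, and $\rho_{\sigma\bb}=a_{t_1}\rho_\bb$. By the ergodic theorem, for each Borel set $Z$ we have almost surely
\[\lim_{T\to\infty}\frac1T\int_0^T(a_t\rho_\bb)(Z)\,dt=\frac1\chi\,\EE\int_0^{t_1}(a_t\rho_\bb)(Z)\,dt=:\rho(Z).\]
The middle expression is countably additive. The left one is nonnegative and $P$-invariant. So $\rho$ is a $P$-invariant probability measure.

Let $Z$ be the set of points that are generic under $U$ for some affine measure. It is $P$-invariant, and $\rho(Z)=1$ by Theorem \ref{thm:EM}. Hence $\rho_\bb(Z)=1$ almost surely. It follows that the $U$-ergodic components of $k_\bb^{-1}\nu_\bb$ are affine. Therefore $\nu_\bb$ is $G$-invariant, and so is $\nu=\EE\nu_\bb$. By ergodicity and Theorem \ref{thm:EM}, $\nu$ is affine. \qed

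\section{Completion of the proof}\label{sec:completion}
We keep the notation of Section \ref{sec:invariance}.

\begin{definition}[Thin section]\label{def:thin}
A \emph{thin section} is a random linear subspace $\Lambda_0\subset\RR^2\oplus\RR^d$, measurable with respect to the past, whose shifts $\Lambda_n$ satisfy:
\begin{enumerate}
\item $\Lambda_n=(b_n\oplus M_n)\Lambda_{n-1}$ almost surely;
\item almost surely the projection $\Id\oplus\,0$ does not map $\Lambda_0$ into itself;
\item $\bH([\Lambda_0]_L)=o(L)$ as $L\to\infty$.
\end{enumerate}
\end{definition}

\subsection{Construction of the section}
Assume that $\vartheta(\nu)=0$. Let $\cF_n$ be generated by $J_{-\infty,n}$ and the vector $\eta_n$. These $\sigma$-algebras increase with $n$, by \eqref{eq:cocycle}.

\begin{claim}\label{claim:xi}
We have $\bI([\xi_0]_L;\cF_0\mid\bb^+)=o(L)$.
\end{claim}
\begin{proof}
A stationary process of finite entropy satisfies $\bI(J_{0,n};J_{-\infty,0})=o(n)$. The line $\RR\eta_0$ is a function of $J_{-\infty,0}$, so $\cF_0$ adds only $\beta_0$ and a sign.

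Let $Y_n$ be the dyadic interval of length $2^{-N}$ that contains $\beta_n$ modulo $2^N$. By \eqref{eq:beta}, $\beta_n-\beta_0$ is a function of $J_{-\infty,n}$. Given this sequence, $Y_0$ leaves at most two possibilities for $Y_n$. Therefore
\[\bH(Y_0\mid J_{-\infty,n})\ge\bH(Y_n\mid J_{-\infty,n})-1=\bH(Y_0\mid J_{-\infty,0})-1.\]
Letting $N\to\infty$ gives $\bI(J_{0,n};\beta_0\mid J_{-\infty,0})\le1$. Using the independence of the future steps, we conclude that
\[\bI(J_{0,n};\cF_0\mid\bb^+)=\bI(J_{0,n};\cF_0)=o(n).\]

Let $\varepsilon>0$. By Lemma \ref{lem:shift} and $\vartheta(\nu)=0$, there is $A$ with $\bH([\alpha_0]_{2L}\mid J_{0,AL})\le\varepsilon L$ for all large $L$. Taking $A$ large, $J_{0,AL}$ also determines $\RR\xi_0$ to level $L$. Together with $[\alpha_0]_{2L}$, a sign and the truncation of $\lfloor\alpha_0\rfloor$, it determines $\xi_0$ to level $L$. Hence
\[\bI([\xi_0]_L;\cF_0\mid\bb^+)\le\bI(J_{0,AL};\cF_0\mid\bb^+)+\bH([\xi_0]_L\mid J_{0,AL})\le\varepsilon L+o(L).\qedhere\]
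\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:method}(b)]
Let $W_0\subset\RR^d$ be the smallest subspace such that the conditional law of $\omega_0$ given $\cF_0$ is carried by one coset of $\operatorname{Hom}(\RR^2,W_0)$. Put
\[\Lambda_0=\{(v,\omega_0v+w):v\in\RR^2,\ w\in W_0\}.\]
This is the smallest $\cF_0$-measurable subspace that almost surely contains the graph of $\omega_0$.

The subspace $(b_1\oplus M_1)\Lambda_0$ is $\cF_1$-measurable and contains the graph of $\omega_1$. So it contains $\Lambda_1$. Their dimensions have the same law, hence they are equal. This proves (1), and by ergodicity the dimension is constant.

For each $v$, the number $\langle\eta_0,\omega_0v\rangle=\det(u_0,v)$ is $\cF_0$-measurable. So $\langle\eta_0,W_0\rangle=0$, and $\omega_0v\notin W_0$ whenever $v\notin\RR u_0$. For such $v$ we have $(v,0)\notin\Lambda_0$. This proves (2).

For (3), put $\Xi=\Lambda_0\cap(\RR s_0\oplus\RR^d)$. Let $\omega^{(1)},\dots,\omega^{(k)}$ be conditionally independent copies of $\omega_0$ given $\cF_0$, independent of $\bb^+$, and put $\xi^{(i)}=\omega^{(i)}s_0$. The differences $\omega^{(i)}-\omega^{(1)}$ vanish on $u_0$, so their images are spanned by the vectors $\xi^{(i)}-\xi^{(1)}$. Given $\varepsilon>0$, we can therefore fix $k$ so that the vectors $(s_0,\xi^{(i)})$ span $\Xi$ with probability at least $1-\varepsilon$.

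Write $Y=([\xi^{(i)}]_{2L})_{i\le k}$. The span is locally Lipschitz on tuples of a given rank, so \eqref{eq:fano} gives $\bH([\Xi]_L\mid Y,\bb^+)\le C\varepsilon L+o(L)$. On the other hand, $\Xi$ is measurable with respect to $(\cF_0,\bb^+)$. By conditional independence and Claim \ref{claim:xi},
\[\bI([\Xi]_L;Y\mid\bb^+)\le\bI(\cF_0;Y\mid\bb^+)\le k\,\bI([\xi_0]_{2L};\cF_0\mid\bb^+)=o(L).\]
Since $\varepsilon$ is arbitrary, $\bH([\Xi]_L\mid\bb^+)=o(L)$.

Let $\Xi'$ be defined using a second independent future. Then $\Lambda_0=\Xi+\Xi'$ almost surely, and $\Lambda_0$ is independent of both futures. Thus
\[\bH([\Lambda_0]_L)=\bH([\Lambda_0]_L\mid\bb^+,\bb'^+)\le2\bH([\Xi]_{2L}\mid\bb^+)+o(L)=o(L).\qedhere\]
\end{proof}

\subsection{The section forces integral traces}
Let $\Lambda_0$ be a thin section. A \emph{word} is a finite sequence in the support of $\mu$, and we use the same letter for its product. The word $wh$ applies $h$ first. Fix a finite set $\cS$ of words containing the empty word. Given words $w_0,\dots,w_4$, put $\gamma_i=w_0^{-1}w_i$, and let $\Theta$ be the list of numbers
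\[\tr\gamma_i,\qquad\tr(\gamma_ih^{-1}\gamma_jh)\qquad(1\le i,j\le4,\ h\in\cS).\]
In this subsection the constants $C$ may change from line to line. They never depend on $n$ or on the parameter $D$ below.

\begin{claim}\label{claim:loops}
For every $D>0$ there are random words $w_0,\dots,w_4$ of length $n$ with the following properties as $n\to\infty$.
\begin{enumerate}
\item An event whose probability is exponentially small for five independent random words has probability $o(1)$.
\item With probability $1-o(1)$, every integer combination of $\Theta$ with coefficients bounded by $n$ is within $2^{-Dn}$ of an algebraic integer of degree at most $g$, all of whose conjugates have modulus at most $2^{Cn}$.
\end{enumerate}
\end{claim}
\begin{proof}
For a word $w$, let $M(w)$ be the cocycle matrix obtained by running $w$ from the marked surface $z_0$. Put $A(w)=w\oplus M(w)$. Let $w$ be a random word of length $n$, independent of the past. Let $L=D'n$, where $D'$ is a large integer depending on $D$, and put
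\[Z=\big([A(wh)\Lambda_0]_L\big)_{h\in\cS}.\]
If $h$ has length $l$, then $A(wh)\Lambda_0$ has the law of $\Lambda_{n+l}$ conditioned on the first $l$ steps spelling $h$. That event has a fixed positive probability. Hence $\bH(Z)=o(n)$. Also $\|A(wh)^{\pm1}\|\le2^{Cn}$ with probability tending to one.

Let $w_0,\dots,w_4$ be conditionally independent copies of $w$ given the past and $Z$. The relative entropy of their joint law with respect to the product law is
\[5\bH(w)-\bH(w_0,\dots,w_4)\le5\,\bI(w;\text{past},Z)\le5\bH(Z)=o(n).\]
An event of product probability $2^{-cn}$ therefore has probability at most $(1+o(n))/cn$. This proves (1).

Let $\Pi$ be the orthogonal projection onto $\Lambda_0$. For an endomorphism $Y$, put $\err(Y)=\|(\Id-\Pi)Y\Pi\|$. This is a seminorm, and
\[\err(YY')\le\|Y\|\err(Y')+\err(Y)\|Y'\|.\]
The matrix $Y_{i,h}=A(w_0h)^{-1}A(w_ih)$ has first block $h^{-1}\gamma_ih$ and second block in $\GL_d(\ZZ)$. All five words give the same value of $Z$, so $\err(Y_{i,h}^{\pm1})\le2^{Cn-L}$.

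Let $\theta$ be an integer combination as in (2). Recall that $\gamma+\gamma^{-1}=\tr(\gamma)\Id$ for $\gamma\in G$. Form the corresponding combination of the matrices $Y+Y^{-1}$, where $Y$ runs over $Y_{i,\emptyset}$ and $Y_{i,\emptyset}Y_{j,h}$. The result is $\theta\Id\oplus\,B$ with $B$ an integer matrix. Its norm is at most $2^{Cn}$, and $\err(\theta\Id\oplus\,B)\le2^{Cn-L}$.

The matrix $B$ is an integer scalar on the kernel of the intersection form. On the symplectic quotient, of dimension $2g$, it is self-adjoint. Its characteristic polynomial there is the square of a Pfaffian of degree $g$. So all eigenvalues of $B$ are algebraic integers of degree at most $g$, with conjugates bounded by $2^{Cn}$.

Let $f$ be the characteristic polynomial of $B$. By the Cayley--Hamilton theorem, $f(\theta\Id\oplus\,B)=f(\theta)(\Id\oplus\,0)$. Hence
\[|f(\theta)|\err(\Id\oplus\,0)\le2^{Cn-L}.\]
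The random variable $\err(\Id\oplus\,0)$ does not depend on $n$, and it is positive by Definition \ref{def:thin}(2). So with probability tending to one, every such $\theta$ is within $2^{(Cn-L)/d}$ of a root of its polynomial $f$. Take $D'$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:method}(c)]
We use Liouville's inequality: distinct algebraic numbers of bounded degree and logarithmic height $O(n)$ differ by at least $2^{-O(n)}$.

\emph{The traces are algebraic.} Let $h\in\cS$. By Lemma \ref{lem:LD} and Claim \ref{claim:loops}(1), with probability tending to one each of $w_1,\dots,w_4$ is at distance at least $1$ from the span of the preceding ones. Their determinant in the space of $2\times2$ matrices then has modulus at least $1$. The same holds for $\gamma_1,\dots,\gamma_4$. Define $4\times4$ matrices
\[S_{ij}=\tr(\gamma_i\gamma_j),\qquad S'_{ij}=\tr(\gamma_ih^{-1}\gamma_jh).\]
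Then $|\det S|\ge1$, and $S^{-1}S'$ is the matrix of $Y\mapsto h^{-1}Yh$ in the basis $\gamma_1,\dots,\gamma_4$. Therefore
\begin{equation}\label{eq:trace}
\tr(h)^2=\tr(S^{-1}S').
\end{equation}

For each large $n$, pick an outcome for which this and Claim \ref{claim:loops}(2) both hold. Replace the entries of $S,S'$ by their algebraic approximations. We obtain an algebraic number $\theta_n$ of degree at most $g^{32}$ and logarithmic height at most $Cn$, with
\[|\theta_n-\tr(h)^2|\le2^{(C-D)n}.\]
If $D$ is large, Liouville's inequality forces $\theta_n=\theta_{n+1}$ for all large $n$. Hence $\tr(h)^2$ equals this common value and is algebraic.

The set $\cS$ is arbitrary, and $b^{-1}=\tr(b)\Id-b$. So all traces of $\Gamma$ are algebraic. Being finitely generated and Zariski dense, $\Gamma$ is conjugate in $\GL_2(\mathbb C)$ into $\SL_2(F)$ for a number field $F$ \cite[Ch.~3]{MR}. The combinations in Claim \ref{claim:loops}(2) thus lie in $F$ and have logarithmic height at most $Cn$. For large $D$, Liouville's inequality shows that they are \emph{equal} to their approximations.

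\emph{The traces are integral.} Otherwise $\Gamma$ is unbounded in $\SL_2(F_v)$ for some finite place $v$. Apply Lemma \ref{lem:LD} over $F_v$ to the functional $Y\mapsto\tr(w_0^{-1}Y)$, whose norm is at least $1$. With Claim \ref{claim:loops}(1), this gives $|\tr\gamma_1|_v>1$ with probability tending to one. But with probability tending to one $\tr\gamma_1$ is an algebraic integer, a contradiction.

\emph{The degree is at most $g$.} The field $\QQ(\Theta)\subset F$ has a primitive element that is an integer combination of $\Theta$, with coefficients bounded in terms of $[F:\QQ]$. For large $n$, this element has degree at most $g$. By \eqref{eq:trace}, $\QQ(\Theta)$ contains $\tr(h)^2$ for every $h\in\cS$. Since $\cS$ is arbitrary, the field $k$ generated by $\tr(h)^2$ over all words $h$ has degree at most $g$.

Finally, $\tr\Ad(h)=\tr(h)^2-1$, and $\Ad(h)^{-1}$ is a polynomial in $\Ad(h)$ over $k$. So for each $\gamma\in\Gamma$, the matrix $\Ad(\gamma)$ is a $k$-linear combination of matrices $\Ad(h)$. Hence $k$ is the invariant trace field.
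\end{proof}

\subsection{Proof of the main results}
Part (1) of Theorem \ref{thm:main} follows from Proposition \ref{prop:method}. Part (2) then follows from Theorem \ref{thm:limits}.

\begin{proof}[Proof of Corollary \ref{cor:orbits}]
Some finitely generated subgroup of $\Gamma$ is Zariski dense and not $g$-integral. Apply Theorem \ref{thm:main}(2) to the uniform measure on its generators. The support of $\lambda_\cM$ is all of $\cM=\overline{Gx}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:directions}]
The passage from walks to geodesics follows Simmons and Weiss \cite{SW}. The law of $\RR s_0$ is the stationary measure of the image of $\mu$ under inversion. Our hypothesis is unchanged by inversion, so it is enough to treat the direction $s_0$.

We first show that $(\sigma^n\bb,x_n)$ almost surely equidistributes with respect to $\mu^{\ZZ}\times\lambda_\cM$. Take $\phi\in C_c(\cH)$ and a function $\psi$ of $b_{-l+1},\dots,b_l$. For $n\ge l$, the conditional expectation of $\psi(\sigma^n\bb)\phi(x_n)$ given the steps up to time $n-l$ is a continuous compactly supported function of $x_{n-l}$. Its integral is $\EE\psi\cdot\lambda_\cM(\phi)$, since $\lambda_\cM$ is invariant. The assertion follows from Theorem \ref{thm:main}(2) and the martingale argument of Lemma \ref{lem:drift}.

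Now let $\phi$ be invariant under $-\Id$, and put $\Phi(\bb,z)=\int_0^{t_1}\phi(a_tF_0^{-1}z)\,dt$. By Lusin's theorem and the ergodic theorem for $\sigma$, equidistribution applies to this bounded function. Its integral is $\chi\lambda_\cM(\phi)$. By \eqref{eq:diag},
\[\int_0^{t_1+\dots+t_N}\phi(a_tF_0^{-1}x)\,dt=\sum_{n<N}\Phi(\sigma^n\bb,x_n).\]
So every limit $\rho$ of the averages along the geodesic from $F_0^{-1}x$ satisfies $\rho+(-\Id)\rho=2\lambda_\cM$. It is $a_t$-invariant, so ergodicity gives $\rho=\lambda_\cM$.

Lastly, write $F_0^{-1}=hk$, where $k$ is the rotation in the statement and $h$ is lower triangular. Since $a_tha_{-t}$ converges as $t\to\infty$, the geodesic from $kx$ equidistributes as well.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:LD}}\label{app}
The group in the lemma is strongly irreducible and proximal, and its Lyapunov exponent $\chi$ is positive. We quote the large deviation estimates for norms and coefficients \cite[Chs.~13--14]{BQbook}. For each $\varepsilon>0$, a random product $w$ of length $l$ satisfies
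\[\|w\|\le e^{(\chi+\varepsilon)l},\qquad|f(wv)|\ge e^{(\chi-\varepsilon)l}\]
outside an event of probability exponentially small in $l$. The bound is uniform in the unit vector $v$ and the unit covector $f$.

Write $\phi(Y)=\tr(AY)$. After rescaling, $\|A\|$ is bounded above and below by positive constants. Split $w=w'w''$ into independent halves, so that $\phi(w)=\tr(w''Aw')$. The following estimates hold outside an event of exponentially small probability.

The matrix $A'=w''A$ has bounded determinant and norm at least $C^{-1}e^{(\chi-\varepsilon)n/2}$. By the Cartan decomposition, it is within bounded distance of a rank one matrix of the same norm. That matrix is a multiple of $v\otimes f$ for some unit $v$ and $f$, which are independent of $w'$. Therefore
\[|\phi(w)|\ge\|A'\|\,|f(w'v)|-C\|w'\|\ge C^{-1}e^{(\chi-\varepsilon)n}-Ce^{(\chi+\varepsilon)n/2}.\]
For $\varepsilon=\chi/4$ and large $n$, this exceeds $1$. \qed

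\begin{thebibliography}{99}
\bibitem{AGY} A.~Avila, S.~Gou\"ezel and J.-C.~Yoccoz. Exponential mixing for the Teichm\"uller flow. \emph{Publ. Math. IH\'ES}, 104:143--211, 2006.
\bibitem{BFMS} U.~Bader, D.~Fisher, N.~Miller and M.~Stover. Arithmeticity, superrigidity, and totally geodesic submanifolds. \emph{Ann. of Math.}, 193:837--861, 2021.
\bibitem{BPS} L.~Barreira, Ya.~Pesin and J.~Schmeling. Dimension and product structure of hyperbolic measures. \emph{Ann. of Math.}, 149:755--783, 1999.
\bibitem{BZ} T.~B\'enard and Z.~Zhang. Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime. arXiv:2605.27008, 2026.
\bibitem{BQ} Y.~Benoist and J.-F.~Quint. Mesures stationnaires et ferm\'es invariants des espaces homog\`enes. \emph{Ann. of Math.}, 174:1111--1162, 2011.
\bibitem{BQbook} Y.~Benoist and J.-F.~Quint. \emph{Random walks on reductive groups}. Springer, 2016.
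\bibitem{BEFR} A.~Brown, A.~Eskin, S.~Filip and F.~Rodriguez Hertz. Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method. Preprint, 2025.
\bibitem{BRH} A.~Brown and F.~Rodriguez Hertz. Measure rigidity for random dynamics on surfaces and related skew products. \emph{J. Amer. Math. Soc.}, 30:1055--1132, 2017.
\bibitem{CE} J.~Chaika and A.~Eskin. Every flat surface is Birkhoff and Oseledets generic in almost every direction. \emph{J. Mod. Dyn.}, 9:1--23, 2015.
\bibitem{EK} M.~Einsiedler and A.~Katok. Invariant measures on $G/\Gamma$ for split simple Lie groups $G$. \emph{Comm. Pure Appl. Math.}, 56:1184--1221, 2003.
\bibitem{EFW} A.~Eskin, S.~Filip and A.~Wright. The algebraic hull of the Kontsevich--Zorich cocycle. \emph{Ann. of Math.}, 188:281--313, 2018.
\bibitem{EM} A.~Eskin and M.~Mirzakhani. Invariant and stationary measures for the $\SL(2,\RR)$ action on moduli space. \emph{Publ. Math. IH\'ES}, 127:95--324, 2018.
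\bibitem{EMM} A.~Eskin, M.~Mirzakhani and A.~Mohammadi. Isolation, equidistribution, and orbit closures for the $\SL(2,\RR)$ action on moduli space. \emph{Ann. of Math.}, 182:673--721, 2015.
\bibitem{Fo} G.~Forni. Deviation of ergodic averages for area-preserving flows on surfaces of higher genus. \emph{Ann. of Math.}, 155:1--103, 2002.
\bibitem{Ho} M.~Hochman. On self-similar sets with overlaps and inverse theorems for entropy. \emph{Ann. of Math.}, 180:773--822, 2014.
\bibitem{KMS} S.~Kerckhoff, H.~Masur and J.~Smillie. Ergodicity of billiard flows and quadratic differentials. \emph{Ann. of Math.}, 124:293--311, 1986.
\bibitem{Le} F.~Ledrappier. Positivity of the exponent for stationary sequences of matrices. In \emph{Lyapunov exponents}, Lecture Notes in Math. 1186, pages 56--73. Springer, 1986.
\bibitem{MR} C.~Maclachlan and A.~W.~Reid. \emph{The arithmetic of hyperbolic 3-manifolds}. Springer, 2003.
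\bibitem{Mc1} C.~T.~McMullen. Teichm\"uller geodesics of infinite complexity. \emph{Acta Math.}, 191:191--223, 2003.
\bibitem{Mc2} C.~T.~McMullen. Dynamics of $\SL_2(\RR)$ over moduli space in genus two. \emph{Ann. of Math.}, 165:397--456, 2007.
\bibitem{MW} Y.~Minsky and B.~Weiss. Nondivergence of horocyclic flows on moduli space. \emph{J. Reine Angew. Math.}, 552:131--177, 2002.
\bibitem{SW} D.~Simmons and B.~Weiss. Random walks on homogeneous spaces and Diophantine approximation on fractals. \emph{Invent. Math.}, 216:337--394, 2019.
\bibitem{So0} O.~N.~Solan. Critical exponent gap and leafwise dimension. arXiv:2404.00700, 2024.
\bibitem{So} O.~N.~Solan. Orbits in Teichm\"uller dynamics admits a critical exponent gap. arXiv:2411.09144, 2024.
\end{thebibliography}
\end{document}
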